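# Universality of Resonances on Large Quantum Graphs

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a metric graph made of a finite graph $\Gamma$ of total length $|L|$ and of $M$ leads attached to distinct vertices, with Kirchhoff conditions everywhere. Its resonances $k_j=\sigma_j+i\tau_j$ lie in a strip below the real axis and have density at most $|L|/\pi$ [DP11]. Colin de Verdière and Truc count the narrow ones by
$$N_{G,\vec l}(\varepsilon)=\liminf_{K\to\infty}\frac1K\#\{j\mid 0\le\sigma_j\le K,\ -\varepsilon\le\tau_j\le0\},$$
and obtain in [CT18]:

**Theorem 0.1.** *If $\Gamma$ has a cycle and the lengths $\vec l$ are rationally independent, then $N_{G,\vec l}(\varepsilon)\ge C\varepsilon^{d(G)/2}$ for small $\varepsilon$, where $C>0$ and $d(G)$ is an integer smaller than the girth.*

Following [GSS13], they conjecture that $d(G)=\min(g-1,M)$, where $g$ is the girth when no vertex has degree one. The second term is the exponent of random matrix theory. It reflects the prediction for which Kottos and Smilansky introduced these graphs as a model of chaotic scattering [KS00, KS03]: at the scale $1/|L|$, a large well connected graph should scatter like a random real symmetric matrix coupled to $M$ channels.

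This prediction is supported by numerics [KS03, KSc04] and by a non-rigorous supersymmetric computation [PW13]. The theorems known to us concern larger scales. Ingremeau [In22] shows that most resonances of a large weakly open graph are close to the real axis. For closed graphs, quantum ergodicity is studied in [AISW21] and mesoscopic statistics in [MO26].

We prove the prediction for typical cubic graphs, with one necessary correction: the couplings to the leads are random, with a law given by a recursion on the infinite tree. We obtain the limit laws of the scattering matrix, of the resonances and of their widths. In the limit, narrow resonances have exactly the exponent $M/2$.

The main idea is that planting a fixed forest with prescribed phases does not change the law of a large random graph. A well chosen forest acts as a Cauchy random matrix, and the effect of such a perturbation can be computed exactly.

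Several ingredients are borrowed:

- The torus of phases comes from [BG00], and the mean value property is the one used in [MPS85].
- The instability of the real solution of a tree recursion is the delocalization mechanism of [AAT73, AW13].
- Local surgery on random regular graphs is used in [BHY19], and comparison with a noisy model is the strategy of [EY17].
- Cauchy matrices were used in scattering theory in [Br95].
- A limit of the form (1.2) below was proposed for cavities, on physical grounds, in [HAO09].

## 1. Main results

We draw a cubic graph $\Gamma$ on $\{1,\dots,n\}$ by pairing its $3n$ half-edges uniformly. The lengths are independent exponential variables of mean 1. Thus $\vec l/|L|$ is uniform on the simplex, and the lengths are almost surely rationally independent. We fix $M\ge1$ and attach one lead to each vertex of $V_0=\{1,\dots,M\}$. The graph is simple with probability bounded below, so our theorems also hold for a uniform simple cubic graph.

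Let $S(k)$ be the $M\times M$ scattering matrix. Let $\mathcal S$ be the compact space of holomorphic maps from the upper half-plane $\mathbb C_+$ to the $M\times M$ contractions, with locally uniform convergence.

**Definition 1.1.** For a fixed $(G,\vec l)$, take $\sigma$ uniform in $[0,K]$ and let $K\to\infty$. We denote by $\mathcal P_{G,\vec l}$ the limit law in $\mathcal S$ of $z\mapsto S(\sigma+z/|L|)$. The distribution of widths is
$$\nu_{G,\vec l}=\lim_{K\to\infty}\frac{\pi}{K|L|}\sum_{0\le\sigma_j\le K}\delta_{-|L|\tau_j}.$$

Both limits exist by Weyl's equidistribution theorem, and $\nu_{G,\vec l}$ has mass at most 1 by [DP11].

The large graph limit is built from two independent objects.

*The random matrix part.* Let $(\lambda_j)$ be the $\mathrm{Sine}_1$ process of density $1/\pi$, which is the bulk limit of the GOE and of the COE. With independent standard Gaussian vectors $g_j\in\mathbb R^M$, put
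$$\mathsf K(z)=\lim_{J\to\infty}\sum_{|\lambda_j|\le J}\frac{g_jg_j^t}{\lambda_j-z}.\tag{1.1}$$

*The tree part.* The map
$$\mathrm{rot}_\theta Z=\frac{Z\cos\theta+\sin\theta}{\cos\theta-Z\sin\theta}$$
multiplies $(Z-i)/(Z+i)$ by $e^{2i\theta}$. Put independent uniform phases on the edges of the infinite binary tree. Starting from the value $i$ at depth $r$, apply $Y=\mathrm{rot}_\theta(Y_1+Y_2)$ up to the root, and call the result $Y^{(r)}$. By the mean value property, $(Y^{(r)}-i)/(Y^{(r)}+i)$ is a bounded martingale, so $Y^{(r)}$ has a limit $Y^\circ$.

Let $\mathsf R$ be the diagonal $M\times M$ matrix whose entries are independent copies of $-1/(Y_1^\circ+Y_2^\circ+Y_3^\circ)$, the $Y_i^\circ$ being independent. We will show that $\Im\mathsf R>0$. We put
$$R_\infty(z)=\Re\mathsf R+(\Im\mathsf R)^{1/2}\,\mathsf K(z)\,(\Im\mathsf R)^{1/2},\qquad S_\infty=\frac{R_\infty-i}{R_\infty+i},\qquad \rho=\frac{\mathsf R-i}{\mathsf R+i}.\tag{1.2}$$
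Given $\mathsf R$, this is the standard GOE model of scattering with mean scattering matrix $\rho$.

**Theorem 1.1.** *As $n\to\infty$, $\mathcal P_{G,\vec l}$ converges weakly, in probability, to the law of $S_\infty$. The joint laws of the values and derivatives at finitely many real points $z$ converge as well. In particular, the limit law of $S(\sigma)$ is the COE Poisson kernel centred at the random matrix $\rho$.*

**Theorem 1.2.** *In the same sense, the point process $\{|L|(k_j-\sigma)\}$ converges to the process of poles of $\det S_\infty$. These poles $x-iy$ have intensity $\pi^{-1}dx\,\nu_M(dy)$, where $\nu_M$ is a probability measure on $(0,\infty)$, and $\nu_{G,\vec l}\to\nu_M$. Hence, at every continuity point $y$,*
$$\frac{\pi}{|L|}\,N_{G,\vec l}\Big(\frac{y}{|L|}\Big)\longrightarrow\nu_M([0,y])\quad\text{in probability.}$$

**Theorem 1.3.** *There are $c,C>0$ such that $c\,y^{M/2}\le\nu_M([0,y])\le C\,y^{M/2}$ for $0<y\le1$.*

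**Remark 1.1.** These results concern individual graphs: in Definition 1.1 only the frequency is averaged. For given $\rho$, a formula for the density of widths was derived by supersymmetry in [SFT99]. Theorem 1.3 takes $n\to\infty$ before $y\to0$, whereas the conjecture of [CT18] concerns a fixed graph.

Unless stated otherwise, convergence of random variables is in probability, and $O_P(1)$ denotes a tight family.

## 2. Finding resonances

### 2.1. The $R$-matrix

At the frequency $k=\sigma+z/|L|$, the edge $e$ has the complex phase $\vartheta_e=\theta_e+zl_e/|L|$, where $\theta_e=\sigma l_e$ modulo $2\pi$. Let $\mathcal M$ be the matrix, indexed by the vertices, obtained by summing over the edges the blocks
$$\begin{pmatrix}-\cot\vartheta_e&1/\sin\vartheta_e\\ 1/\sin\vartheta_e&-\cot\vartheta_e\end{pmatrix}.$$
It sends the vertex values of a solution to the sums of its outgoing derivatives, divided by $k$.

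Put $R=-\mathcal M^{-1}$, and let $R_0$ be its restriction to $V_0$. For $z\in\mathbb C_+$ these matrices are symmetric with positive definite imaginary part, and
$$S=(R_0-i)(R_0+i)^{-1}.$$
The zeros of $\det S$ in $\mathbb C_+$ are the conjugates of the non-real resonances, with multiplicity [KS03].

By Weyl's theorem, $\mathcal P_{G,\vec l}$ is the law of $S$ when the $\theta_e$ are independent and uniform. From now on a graph carries both lengths and phases, and $\mathbb P_n$ is the law of $(\Gamma,\vec l,\theta)$.

### 2.2. Probes

Consider the operator
$$\mathcal D(u,p)=|L|\big((-p',u')-\theta_el_e^{-1}(u,p)\big),$$
where $u$ is continuous and the outgoing values of $p$ sum to zero at each vertex. It is real and self-adjoint, with discrete spectrum $(E_j)$. A solution of $\mathcal Df=zf$ rotates by $\vartheta_e$ along $e$. Hence $R(z)$ is the $uu$ entry of the kernel of $(\mathcal D-z)^{-1}$ for the measure $dt/|L|$. Let $(u_j,p_j)$ be a real orthonormal eigenbasis, chosen uniformly at random within each eigenspace.

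A *probe* $x$ is a uniform point $t$ of the metric graph together with a uniform angle $\varphi$. We write $dx$ for its law. We regard $x$ as a vertex of degree 2, cutting its edge into two edges with phases $\theta_et/l_e+\varphi$ and $\theta_e(1-t/l_e)-\varphi$. These phases are independent and uniform, and $R$ is unchanged at the other vertices.

Put $\phi_j(x)=u_j(t)\cos\varphi+p_j(t)\sin\varphi$, and $\phi_j(w)=u_j(w)$ at a vertex $w$. Then
$$\int\phi_j\phi_l\,dx=\tfrac12\delta_{jl},\qquad R(x,\cdot\,;z)=\sum_j\frac{\phi_j(x)\,\phi_j}{E_j-z}\quad\text{in }L^2,\tag{2.1}$$
$$R(x,x';z)-R(x,x';z')=\sum_j\phi_j(x)\phi_j(x')\Big(\frac1{E_j-z}-\frac1{E_j-z'}\Big).\tag{2.2}$$
In particular,
$$\int|R(x,x';z)|^2dx'=\frac{\Im R(x,x;z)}{2\Im z}.\tag{2.3}$$
We put $m(z)=2\int R(x,x;z)\,dx$, so that $\Im m(z)=\sum_j\Im(E_j-z)^{-1}$. All these objects are stationary under real translations of $z$.

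### 2.3. The mean value property

The matrix $R$ is holomorphic in the variables $e^{i\vartheta_e}$ on the unit polydisc. So is $m$, thanks to the average over $\varphi$. Averaging a holomorphic function over some of the phases therefore amounts to setting the corresponding variables to 0, that is, to replacing those blocks by $i\,\mathrm{Id}$. When all phases are averaged we speak of the *central value*. It is $\mathrm{diag}(i/\deg)$ for $R$, and $i$ for $m$.

**Lemma 2.1.** *Let $F$ be holomorphic from the polydisc to $\mathbb C_+$, with central value $F_0$. Then $\mathbb E|F|^{1/2}\le\sqrt2\,|F_0|^{1/2}$. If, along a sequence, $F_0=i$ and $\Im F\to1$, then $F\to i$.*

*Proof.–* The first claim follows from $|F|^{1/2}\le\sqrt2\,\Re(-iF)^{1/2}$. For the second, $\mathbb Ee^{itF}=e^{-t}$ for all $t>0$, so $\mathbb Ee^{it\Re F}\to1$. $\square$

Applied to $v^tRv$ with $v$ real, the lemma shows that the entries of $R$ are $O_P(1)$. So is $1/R(x,x)$.

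Stationarity and the central values give
$$\mathbb E\sum_j\delta_{E_j}=\frac{dE}{\pi},\qquad \mathbb E\sum_j\phi_j(w)^2\delta_{E_j}=\frac{dE}{3\pi}.\tag{2.4}$$
Consequently $\sum_j(1+\phi_j(w)^2)E_j^{-2}$ is $O_P(1)$, and its part with $|E_j|>J$ has mean $O(1/J)$. By (2.2), the real quantities $R_0(0)$ and $m(0)$ are $O_P(1)$ too.

## 3. The infinite tree

For a law $\mu$ on the closed upper half-plane, with $\infty$ included, let $\mathcal T\mu$ be the law of
$$Z=Y_1+Y_2,\qquad Y_i=\mathrm{rot}_{\theta_i}Z_i.$$
Here the $Z_i$ have law $\mu$, the $\theta_i$ are uniform, and all four are independent. The map $\mathcal T$ is weakly continuous, and $\mathbb P(|Z|>s\mid Z_1,Z_2)\le C/s$.

For a fixed point of $\mathcal T$, the probability of being real equals its own square. So a fixed point is either carried by $\mathbb C_+$, or is the *real fixed point*, for which the $Y_i$ are standard Cauchy variables.

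The function $\xi(Z)=|Z+i|^2/\Im Z$ is invariant under the maps $\mathrm{rot}_\theta$, which include $Z\mapsto-1/Z$. By Cauchy–Schwarz, $\xi(Z+Z')\le\xi(Z)+\xi(Z')$.

**Lemma 3.1.** *For a fixed point carried by $\mathbb C_+$, all moments of $\xi=\xi(Z)$ are finite.*

*Proof.–* The variables $\xi_i=\xi(Y_i)$ are independent copies of $\xi$, and $\Im Z\ge1/\xi_i$. Hence
$$\xi\le|Z+i|^2\min(\xi_1,\xi_2),\qquad \xi\le2\max(\xi_1,\xi_2).$$
The first bound shows that $f(t)=\mathbb P(\xi>e^t)$ satisfies $f(t)\le f(3t/4)^2+Ce^{-t/8}$.

Choose $t_0$ large, with $f(t_0)\le1/4$. Then choose $c>0$ small enough that $f(t)\le\frac12e^{-ct}$ on $[t_0,4t_0/3]$. The recursive inequality propagates this bound to all $t\ge t_0$. So $\mathbb E\xi^s<\infty$ for some $0<s\le1/4$.

The two bounds together give $\mathbb E\xi^{p+s}\le C_p\,\mathbb E\xi^p\,\mathbb E\xi^s$, and we conclude by induction. $\square$

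**Lemma 3.2.** *A fixed point carried by $\mathbb C_+$ is the law of $Z^\circ=Y_1^\circ+Y_2^\circ$.*

*Proof.–* Realize the fixed point on the whole tree, so that the values of $Z$ at each depth are independent of each other and of the phases above them. Let $\theta$ denote the family of all phases.

The mean value property and martingale convergence give $\mathbb E[f(Z)\mid\theta]=f(Z^\circ)$. This holds for $f(Z)=(Z-i)/(Z+i)$ and for $f(Z)=\log(Z+w)$ with $w\in\mathbb C_+$. The first choice shows that $\Im Z^\circ>0$. The second gives
$$\delta:=\mathbb E\Big[\log\frac{|Z-\overline{Z^\circ}|^2}{4\,\Im Z\,\Im Z^\circ}\,\Big|\,\theta\Big]=\mathbb E\Big[\log\frac{\Im Z^\circ}{\Im Z}\,\Big|\,\theta\Big].$$
The first logarithm is a non-negative function of the hyperbolic distance from $Z$ to $Z^\circ$, and vanishes only if $Z=Z^\circ$. By Lemma 3.1, $\mathbb E\delta<\infty$.

Define $\delta_i$ in the same way from $(Y_i,Y_i^\circ)$, or equivalently from $(Z_i,Z_i^\circ)$. Put $y_i=\Im Y_i^\circ$. Concavity of the logarithm gives
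$$(y_1+y_2)\,\delta\le y_1\delta_1+y_2\delta_2.\tag{3.1}$$

Take an independent copy $Y_0^\circ$, and put $\omega(Z,Y)=\Im Z\,\Im Y/|Z+Y|^2$. Multiply (3.1) by $y_0/|Y_0^\circ+Y_1^\circ+Y_2^\circ|^2$ and take expectations. The left side becomes $\mathbb E[\delta\,\omega(Z^\circ,Y_0^\circ)]$. By symmetry between the three branches, the right side becomes $\mathbb E[\delta_1\,\omega(Y_1^\circ,Y_0^\circ+Y_2^\circ)]$. These two finite numbers are equal, because $\omega(\mathrm{rot}_\theta Z,Z')=\omega(Z,\mathrm{rot}_\theta Z')$.

So (3.1) is an equality almost surely. By strict concavity, $\Im Y_1/y_1=\Im Y_2/y_2$. These two variables are independent, hence constant. The constant is 1, since $\mathbb E\Im Y_1=\mathbb Ey_1=1$. Therefore $\delta=0$. $\square$

The next lemma says that the real fixed point is unstable. Take a complete binary tree of depth $r$ with uniform phases. Give its leaves independent, identically distributed pairs consisting of a number $Z_a$ and a possible mark. We assume that $Z_a$ has the real fixed law and that a leaf is marked with probability at least $1/100$. Let $u$ solve $(\mathcal M+\mathrm{diag}\,Z_a)u=-\delta_{\rm root}$, and put $c_a=-Z_au(a)$.

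**Lemma 3.3.** *The $c_a$ are almost surely non-zero. Moreover $\sum_{a\ \rm marked}c_a^2\to\infty$ as $r\to\infty$, uniformly over such laws.*

*Proof.–* Write $p$ for the downward derivative of $u$ with respect to the phase. The ratios $Y=p/u$ at the upper ends of the edges are independent standard Cauchy variables, and they are independent of the leaf data. The quantity $u^2+p^2$ is constant on each edge. From an edge to its $i$-th child it is multiplied by
$$\frac{1+Y_i^2}{1+(Y_1+Y_2)^2}.$$
At a leaf, $c_a^2=(u^2+p^2)Z_a^2/(1+Z_a^2)$. This proves the first claim.

Let $\Omega_r$ be the sum, over the descending paths of length $r$, of the products of these factors. For $b_1,b_2,\lambda>0$,
$$(\lambda b_1+b_2/\lambda)(\lambda b_2+b_1/\lambda)\ge(b_1+b_2)^2 .$$
Applying this with $b_i=1+Y_i^2$ and using symmetry, we get $\mathbb E\log\Omega_{r+1}\ge\mathbb E\log\Omega_r+\kappa$, where
$$\kappa=\mathbb E\log(2+Y_1^2+Y_2^2)-\mathbb E\log\big(1+(Y_1+Y_2)^2\big).$$
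Now $\mathbb E\log(b^2+Y^2)=2\log(1+b)$ for $b>0$, and $t\mapsto\log(1+e^t)$ is convex. Hence
$$\kappa=2\,\mathbb E\log\big(1+\sqrt{2+Y^2}\big)-2\log3\ \ge\ 2\log\frac{2+\sqrt2}{3}>0.$$

Also $\mathbb E\Omega_r^{1/4}\le C^r$, so $\mathbb E(\log^+\Omega_r)^2\le Cr^2$. It follows that $\Omega_r\ge e^{\kappa r/2}$ with probability bounded below.

For a small constant $c$, each leaf is marked and has $|Z_a|\ge c$ with probability at least $1/200$. Given the weights, such leaves carry at least $\Omega_r/400$ with probability at least $1/400$. So the marked sum is exponentially large with probability bounded below.

Finally, apply this to the $2^{r_0}$ independent subtrees at depth $r_0$. Let $r\to\infty$, and then $r_0\to\infty$. $\square$

## 4. Large graphs

### 4.1. Geometric preliminaries

Fix a forest $\mathcal F$ with degrees 1, 2 or 3, and a probability density $h$ for its phases. To *plant* $\mathcal F$ in a graph $\Gamma$ of law $\mathbb P_{n'}$, give its edges independent exponential lengths and draw its phases according to $h$. Then glue its leaves to independent probes $x_1,\dots,x_q$ of $\Gamma$. After erasing the vertices of degree 2, we get a cubic graph $\Gamma'$ with $n=n'+O(1)$ vertices.

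**Lemma 4.1.** *Up to relabelling the vertices outside $V_0$, the law of $\Gamma'$ is at total variation distance $o(1)$ from $\mathbb P_n$. If $h$ is constant, the position of $\mathcal F$ in $\Gamma'$ is asymptotically uniform. In that case a vertex of degree 2 of $\mathcal F$ is asymptotically a probe of $\Gamma'$.*

*Proof.–* Assume first that $h$ is constant and that no vertex has degree 2. Call a copy of $\mathcal F$ in a cubic graph *clean* if it avoids $V_0$ and no other edge joins two of its vertices.

Delete a clean copy and merge the two remaining edges at each leaf. This gives a pairing on $n'$ vertices with $q$ distinct marked edges, and each such object arises the same number of times. The lengths agree up to a density $(\#\text{edges}/|L|)^q\to1$, since $e^{-l}dl\,dt=e^{-l'}e^{-l''}dl'dl''$ for $l'=t$ and $l''=l-t$. The phases agree exactly.

So, up to $o(1)$, the law of $\Gamma'$ with its planted copy is $\mathbb P_n$ times the counting measure on clean copies, normalized. The number of copies has a deterministic upper bound $c\,n^{\#\text{components}}$, obtained by counting as in a tree. The expected number of cycles of any fixed length is bounded. Hence the number of clean copies is $1-o_P(1)$ times this bound, which proves the first case.

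A general $h$ multiplies the measure by a function of mean 1 of the phases of the copy. Vertices of degree 2 do the same with its lengths. Two random copies are disjoint with probability tending to 1. Therefore the average of this function over all copies tends to 1 in $L^1$: compute the variance for bounded functions, then approximate. $\square$

We compare $R$ with the matrix $R'$ of $\Gamma'$ at the same complex frequency. This multiplies $z$ by $|L'|/|L|=1+o_P(1)$. By the Schwarz–Pick lemma, the effect on $v^tR'v$ is $o_P(\Im\, v^tR'v)$, and we ignore it.

**Lemma 4.2.** *For $x,x'$ in $\Gamma$,*
$$R'(x,x')=R(x,x')+\sum_{a,b}R(x,x_a)B_{ab}R(x_b,x'),\qquad B=O_P(1).$$
*Consider the values and derivatives of finitely many columns of $R'$ at finitely many vertices or probes. They depend continuously, in probability and uniformly in $n$, on the complex phases of $\mathcal F$ and on the entries of $R$ involved.*

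*Proof.–* With leads at its leaves, $\mathcal F$ has no bound state, because a solution vanishing on the leads vanishes on each edge in turn. So its scattering matrix $S_{\mathcal F}$ and its scattering solutions are continuous in the phases, for $\Im\vartheta_e\ge0$.

Let $S_X$ be the scattering matrix of $\Gamma$ with leads at the $x_a$. Matching the waves, all the quantities in the statement, and $B$, are continuous functions divided by $\Delta=\det(1-S_{\mathcal F}S_X)$. The central value of $S_X$ is $-1/3$, so $\mathbb E\log|\Delta|\ge q\log(2/3)$. Since $|\Delta|\le2^q$, we get $1/\Delta=O_P(1)$. $\square$

### 4.2. Asymptotics of $R(iy)$

With probability tending to 1, the balls of radius $r$ around the vertices of $V_0$ are disjoint trees. Let $\mathsf R^{(r)}$ be the depth $r$ approximation of $\mathsf R$, computed from their phases.

**Proposition 4.1.** *Let $z=iy_n$, where $y_n\to\infty$ arbitrarily slowly and $y_n=o(n)$.*

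1. *We have $\Im Y^\circ>0$ almost surely. The law $\mu$ of $-1/R(x,x;z)$ under $dx$ converges to the law of $Z^\circ$.*
2. *We have $R_0(z)-\mathsf R^{(r)}\to0$ as $n\to\infty$ and then $r\to\infty$.*

*Proof.–* We pass to subsequences freely, and assume that the random measure $\mu$ converges in law. Put $v(x)=\Im R(x,x)$. Plant a binary tree of depth $r$ with uniform phases, and use primes for $\Gamma'$. By Lemma 4.1, the root $x_0$ is asymptotically a probe of $\Gamma'$. By (2.3) and Lemma 4.2,
$$R(x_a,x_b)\to0\quad(a\ne b),\qquad R'(x,x)-R(x,x)=O_P\big(v(x)/y_n\big)\tag{4.1}$$
for an independent probe $x$. In particular $\mu'-\mu\to0$.

*The limit is a fixed point.* Take $r=1$. Given $\Gamma$, the law of $-1/R'(x_0,x_0)$ is asymptotically $\mathcal T\mu$. Given $\Gamma'$, it is asymptotically $\mu'$. Hence
$$\mathbb E\big[F(\mu)\,(\mu(f)-\mathcal T\mu(f))\big]\to0$$
for all continuous $F$ and $f$. So the limit of $\mu$ is almost surely a fixed point. By Lemma 3.2 there are at most two fixed points.

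*The limit is not the real one.* Suppose it is, with probability $\alpha>0$. Let $\mathcal E$ be the event that $\mu$ lies in a small fixed neighbourhood of the real fixed point. Let $v_*>0$ be an upper $\frac1{100}$-quantile of $v$ under $dx$. We estimate $\mathbb P(\mathcal E,\ v'(x_0)>2v_*)$ in two ways.

By (4.1), the set $\{v'>2v_*\}$ has measure at most $\frac1{100}+o_P(1)$. So, with probability tending to 1, the upper $\frac1{50}$-quantile of $v'$ is at most $2v_*$. This quantile depends only on $\Gamma'$, and so does $\mathcal E$ up to a negligible event. Therefore
$$\mathbb P(\mathcal E,\ v'(x_0)>2v_*)\le\alpha/50+o(1).\tag{4.2}$$

On $\Gamma$, the function $u=R'(\cdot,x_0)$ has the form $\sum_ac_aR(\cdot,x_a)$. Every edge contributes a non-negative amount to $v'(x_0)=u^*(\Im\mathcal M')u$. Keeping only the edges of $\Gamma$, we get
$$v'(x_0)\ge\mathcal Q(c):=\sum_{a,b}\bar c_a\,\Im R(x_a,x_b)\,c_b .$$

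Let $c^0$ be computed with real phases on the tree and with the off-diagonal entries $R(x_a,x_b)$ set to zero. By Lemma 4.2, $c-c^0\to0$. On $\mathcal E$, Lemma 3.3 gives $1/c_a^0=O_P(1)$. Hence
$$\mathcal Q(c-c^0)=o_P(\Sigma),\qquad\Sigma=\sum_a|c_a^0|^2v(x_a).$$

Adding $\pi$ to the phase of the edge ending at $x_a$ changes the sign of $c_a^0$ and of no other coefficient. Over these independent signs, $\mathcal Q(c^0)$ has mean $\Sigma$ and second moment at most $3\Sigma^2$. By the Paley–Zygmund inequality, it is at least $\Sigma/2$ with probability at least $1/12$.

Mark the leaves with $v(x_a)\ge v_*$. By Lemma 3.3, for $r$ large we have $\Sigma>5v_*$ with conditional probability at least $1/2$ given $\mathcal E$. So the left side of (4.2) is at least $\alpha/24-o(1)$. This is a contradiction, and part 1 follows.

*Part 2.* Plant $M$ stars with three edges. Their centres are asymptotically uniform vertices. By exchangeability, (4.1) and part 1, $R_0(z)$ converges in law to $\mathsf R$.

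Let $f(Z)=(Z-i)/(Z+i)$. By Section 2.3, the conditional expectation of $f(R(w,w))$, given the phases in the ball of radius $r$, is $f(\mathsf R_w^{(r)})+o_P(1)$. Hence
$$\mathbb E\big|f(R(w,w))-f(\mathsf R^{(r)}_w)\big|^2\to\mathbb E|f(\mathsf R_w)|^2-\mathbb E|f(\mathsf R_w^{(r)})|^2,$$
and this tends to 0 as $r\to\infty$. $\square$

Since $y_n$ may grow arbitrarily slowly, the proposition also holds in the iterated limit $n\to\infty$, then $y\to\infty$.

**Corollary 4.1.**

1. *Let $x_1,\dots,x_P$ be independent probes. Then $m(iy)$ and $\frac2P\sum_aR(x_a,x_a;iy)$ tend to $i$ as $n$, then $P$, then $y$ tend to infinity.*
2. *For every $J$,*
$$\lim_{T\to\infty}\limsup_{n\to\infty}\ \mathbb E\sum_{|E_j|\le J}\int_{\phi_j^2>T}\phi_j^2\,dx=0.$$

*Proof.–* The variable $v=\Im R(x,x;iy_n)$ has mean $1/2$. Its limit in law, $\Im(-1/Z^\circ)$, has the same mean, because the circles on which $Y_1^\circ$ and $Y_2^\circ$ are uniform lie inside $\mathbb C_+$. So $v$ is uniformly integrable. The imaginary parts in part 1 therefore tend to 1, and Lemma 2.1 applies.

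By stationarity, the expectation in part 2 has the form $J\,\eta_n(T)$. For $|E_j|\le y$, the $j$-th term of $\Im R(x,x;iy)$ is at least $\phi_j(x)^2/2y$. With $v=\Im R(x,x;iy)$, it follows that
$$\eta_n(T)\le2\,\mathbb E[v;\ v>T/2y].$$
Let $n$, then $T$, then $y$ tend to infinity, and use the uniform integrability. $\square$

## 5. Planting a Cauchy matrix

In this section $z$ ranges over a fixed finite subset of $\mathbb C_+$.

### 5.1. The forest

Let $A=\mathrm{diag}(a_1,\dots,a_N)$ be a real random matrix, independent of $\Gamma$. Take $NP$ independent probes $x_{l,a}$ and independent uniform signs $\epsilon_{l,a}$. Let $b$ be the matrix whose $l$-th column is $\sqrt{2/P}\sum_{a\le P}\epsilon_{l,a}\delta_{x_{l,a}}$. Put
$$\mathsf B_P=(Rb)|_{V_0},\qquad \mathsf F_P=b^tRb,\qquad R^\sharp=R_0-\mathsf B_P(\mathsf F_P+A)^{-1}\mathsf B_P^t.\tag{5.1}$$
The matrix $-(\mathsf F_P+A)^{-1}$ has positive imaginary part and central value $-(i+A)^{-1}$. By Lemma 2.1 it is $O_P(1)$, uniformly in $P$.

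**Proposition 5.1.** *Fix $N$, $P$, the law of $A$, and $\varepsilon>0$. There is a coupling of two graphs $\Gamma\subset\Gamma'$, each asymptotically of the standard law in total variation, with the following properties.*

1. *For $n$ large, $\|R'_0-R^\sharp\|\le\varepsilon$ with probability at least $1-\varepsilon$.*
2. *The signs and $A$ are independent of the data formed by $\Gamma$, the probes, and $\Gamma'$ without its phases.*
3. *The two graphs agree on any fixed neighbourhood of $V_0$, with probability tending to 1.*

*Proof.–* We first use exact phases. Take a cubic tree with $P'$ leaves, give phase 0 to its inner edges, and give uniform phases to its outer edges. It acts as a single vertex of degree $P'$. Plant $N$ such trees in a standard graph. Call the result $\Gamma$, and let $o_l$ be a point on an inner edge of the $l$-th tree.

Apply Lemma 2.1 to the vectors $\sqrt{P'}\delta_{o_l}\pm\delta_x$. It shows that the entries $R(o_l,\cdot)$ tend to 0 as $P'\to\infty$, uniformly in $n$. Thus the $o_l$ act as Dirichlet vertices.

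To get $\Gamma'$, add $N$ hubs of degree $P+1$, again realized as cubic trees with inner phases 0. Join the $l$-th hub to each $x_{l,a}$ by an edge of phase $\epsilon_{l,a}\pi/2$. Join it to $o_l$ by an edge of phase $\beta_l$, where $-\cot\beta_l=Pa_l/2$.

An edge of phase $\epsilon\pi/2$ has the block $\left(\begin{smallmatrix}0&\epsilon\\ \epsilon&0\end{smallmatrix}\right)$. Apart from the new entries at the $o_l$, we therefore have
$$\mathcal M'=\begin{pmatrix}\mathcal M&\sqrt{P/2}\;b\\ \sqrt{P/2}\;b^t&PA/2\end{pmatrix}.$$
The Schur complement formula gives (5.1). The omitted entries enter that formula only through products with $R(o_l,\cdot)$. So $R_0'-R^\sharp\to0$ as $P'\to\infty$.

Fix $P'$ large, and replace each exact phase by a uniform phase in a small interval around it. By Lemma 4.2, this changes $R$ and $R'$ arbitrarily little. The same holds for the terms $zl_e/|L|$ on the new edges.

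Now both $\Gamma$ and $\Gamma'$ are obtained by planting a forest whose phases have a density, so Lemma 4.1 applies to both. The probes of the original graph and those of $\Gamma$ can be coupled to agree with probability tending to 1. Properties 2 and 3 hold by construction. $\square$

### 5.2. The Gaussian limit

In the rest of this section, $g_j\in\mathbb R^N$ are independent standard Gaussian vectors, independent of $\Gamma$. Let $\Phi_j=(\phi_j(w))_{w\in V_0}$. Define the series, convergent in $L^2$ given $\Gamma$,
$$\mathsf B(z)=\sum_j\frac{\Phi_jg_j^t}{E_j-z},\qquad \mathsf F(z)=m(z)\,\mathrm{Id}+\sum_j\frac{g_jg_j^t-\mathrm{Id}}{E_j-z}.$$

**Lemma 5.1.** *Let $n\to\infty$ and then $P\to\infty$. The Prokhorov distance between the law of $(\mathsf B_P,\mathsf F_P)$ given $\Gamma$ and the probes, and the law of $(\mathsf B,\mathsf F)$ given $\Gamma$, tends to 0.*

*Proof.–* Put $g_j^P=b^t\phi_j$. The number of $j$ with $|E_j|\le J$ is $O_P(1)$. By (2.1) and Corollary 4.1(2), their empirical covariances $\frac2P\sum_a\phi_j(x_{l,a})\phi_{j'}(x_{l,a})$ tend to $\delta_{jj'}$, and $\max_a\phi_j(x_{l,a})^2/P\to0$. By the central limit theorem for the signs, these $g_j^P$ are asymptotically independent standard Gaussian vectors.

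Expand $\mathsf B_P$, and the terms of $\mathsf F_P$ involving two distinct probes, by (2.1). By orthogonality, the contributions of $|E_j|>J$ have mean square $O(1/J)$, uniformly in $P$. The other contributions are asymptotically the corresponding terms of the two series.

There remain the diagonal sums $\frac2P\sum_aR(x_{l,a},x_{l,a};z)$. By (2.2), their increment from $iy$ to $z$ is asymptotically $m(z)-m(iy)$. By Corollary 4.1(1), their value at $iy$ is close to $m(iy)$ for large $y$. So they are asymptotically $m(z)$. $\square$

From now on, $R^\sharp$ denotes (5.1) with $\mathsf B,\mathsf F$ in place of $\mathsf B_P,\mathsf F_P$. Its law is unchanged if $A$ is conjugated by an independent orthogonal matrix, so $A$ need not be diagonal.

### 5.3. The Cauchy perturbation

We take $A=(N/y)\,\mathcal C$, where $\mathcal C$ is the standard $N\times N$ Cauchy matrix of Appendix A.

**Proposition 5.2.** *Let $n$, then $N$, then $y$ tend to infinity. Given $\Gamma$, the law of $R^\sharp$ is asymptotically that of (1.2) with $\mathsf R$ replaced by $R_0(iy)$.*

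*Proof.–* For a bounded self-adjoint operator $\mathcal X$ on $\mathbb R^M\oplus\ell^2$, put
$$[\mathcal X](z)=\mathcal X_{11}-\mathcal X_{12}(\mathcal X_{22}-1/z)^{-1}\mathcal X_{21}.$$
For fixed $z\in\mathbb C_+$, this is Lipschitz in $\mathcal X$ on bounded sets.

Let $H=\mathrm{diag}(E_j)$, let $\Phi$ have rows $\Phi_j^t$, and let $v_j=(\Phi_j,e_j)$, where $(e_j)$ is the standard basis of $\ell^2$. Define
$$\mathcal X(z)=\begin{pmatrix}R_0(z)&\Phi^t(H-z)^{-1}\\ (H-z)^{-1}\Phi&(H-z)^{-1}\end{pmatrix},\qquad \mathcal B=\sum_j\frac{v_jg_j^t}{E_j}.$$
We will use the identity
$$\frac1{E-z}=\frac1E-\frac1{E^2}\Big(\frac1E-\frac1z\Big)^{-1}.\tag{5.2}$$

Border $\mathcal X(0)-(0\oplus z^{-1})$ by $\mathcal B$, $\mathcal B^t$ and $\mathsf F(0)+A$. Eliminate the last two blocks in either order. By (2.2) and (5.2), this gives
$$R^\sharp=[\mathcal X^\sharp],\qquad \mathcal X^\sharp=\mathcal X(0)-\mathcal B\,(\mathsf F(0)+A)^{-1}\mathcal B^t .$$

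The matrix $\mathsf F(0)$ is real, and Cauchy laws are equivariant. So, given $\Gamma$ and the $g_j$, the operator $\mathcal X^\sharp$ has the law of $\Re\mathcal Z+W\mathcal CW^t$, where
$$\mathcal Z=\mathcal X(0)-\frac{\mathcal B}{\sqrt N}\Big(\frac{\mathsf F(0)}N+\frac iy\Big)^{-1}\frac{\mathcal B^t}{\sqrt N},\qquad WW^t=\Im\mathcal Z.$$

Let $N\to\infty$. The inverse in this formula has norm at most $y$. In $\mathcal B/\sqrt N$ and $\mathsf F(0)/N$, the terms with $|E_j|>J$ have mean square Hilbert–Schmidt norm at most $2\sum_{|E_j|>J}|v_j|^2E_j^{-2}$, uniformly in $N$. The remaining multiples of the identity are $O_P(1/N)$. The finitely many remaining vectors $g_j/\sqrt N$ become orthonormal. Hence, by (5.2),
$$\mathcal Z\longrightarrow\mathcal X(0)-\sum_j\frac{v_jv_j^t}{E_j^2}\Big(\frac1{E_j}+\frac iy\Big)^{-1}=\mathcal X(iy)$$
in trace norm. By the bounds following (2.4), this convergence is uniform in $n$.

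Finally let $y\to\infty$. We have
$$\|(H-iy)^{-1}\|\le\frac1y,\qquad \|(H-iy)^{-1}\Phi\|^2=\frac{\|\Im R_0(iy)\|}{y},\qquad \operatorname{tr}\Im(H-iy)^{-1}=\Im m(iy)\to1.$$
Since $R_0(iy)=O_P(1)$, Lemma A.1 applies and gives the result. $\square$

## 6. Proof of the main theorems

### 6.1. The scattering matrix

Let $\Psi$ be a continuous function on $\mathcal S$ depending on finitely many values. Such functions are dense in $C(\mathcal S)$. We regard $\Psi$ as a function of $R_0$, and put $\psi(\mathsf R)=\mathbb E[\Psi(R_\infty)\mid\mathsf R]$. This is a bounded continuous function of the matrix $\mathsf R$.

Let $F_n$ be any function of the metric graph with its leads, not depending on the phases, with $|F_n|\le1$. The following hold up to errors that can be made arbitrarily small for large $n$:
$$\mathbb E_n\big[F_n\,\Psi(R_0)\big]\approx\mathbb E\big[F_n(\Gamma')\,\Psi(R_0')\big]\approx\mathbb E\big[F_n(\Gamma')\,\psi(R_0(iy))\big]\approx\mathbb E_n\big[F_n\,\psi(\mathsf R^{(r)})\big].$$
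The first step is Proposition 5.1. In the second we average over the signs and $A$, on which $F_n(\Gamma')$ does not depend, using Lemma 5.1 and Proposition 5.2. The third uses Proposition 4.1(2) and Proposition 5.1(3). The parameters are chosen in the order $r,y,N,P,P'$, then the small intervals, and $n$ last.

Given a metric graph whose balls around $V_0$ are disjoint trees, the law of $\mathsf R^{(r)}$ is fixed. Hence
$$\mathbb E_n\big[F_n\,(\Psi(R_0)-\mathbb E\Psi(R_\infty))\big]\to0 .$$
Taking for $F_n$ the sign of $\mathcal P_{G,\vec l}(\Psi)-\mathbb E\Psi(R_\infty)$ proves the first statement of Theorem 1.1.

### 6.2. The resonances

The function $\det S_\infty$ is a meromorphic inner function. As $y\to\infty$, $\det S_\infty(iy)\to\det\rho$. This limit is almost surely non-zero. Indeed, $\rho_w=0$ means $Y_1^\circ+Y_2^\circ+Y_3^\circ=i$, and the rotation invariant law of $Y_1^\circ$ has no atom with imaginary part less than 1.

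So $\det S_\infty$ is a Blaschke product. If $x_j+i\gamma_j$ are its zeros, its argument $\Theta$ on the real axis satisfies
$$\Theta'(x)=\sum_j\frac{2\gamma_j}{(x-x_j)^2+\gamma_j^2}.\tag{6.1}$$
The eigenvalues of $S_\infty(x)$ turn monotonically, and one of them passes through 1 at each $\lambda_j$. Therefore $\mathbb E\Theta'=2$. By stationarity the zeros have an intensity $\pi^{-1}dx\,\nu_M(d\gamma)$, and (6.1) shows that $\nu_M$ has mass 1.

Consider now any sequence of graphs for which $\mathcal P_{G,\vec l}$ converges to the law of $S_\infty$. By Hurwitz's theorem, the resonances converge in law in the open lower half-plane. By Fatou's lemma, $\liminf\nu_{G,\vec l}(O)\ge\nu_M(O)$ for every open $O\subset(0,\infty)$. Since $\nu_{G,\vec l}$ has mass at most 1, it converges weakly to $\nu_M$ on $[0,\infty)$. In particular no mass accumulates at the real axis, and Theorem 1.2 follows.

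With probability close to 1, a small fixed disc around a given real point therefore contains no resonance. On its upper half, $-\log|\det S|$ is non-negative, harmonic, zero on the diameter and $O_P(1)$ at an interior point. So it is $O_P(1)$ on a smaller half-disc. By the reflection formula $S(\bar z)=(S(z)^*)^{-1}$, the matrix $S$ is $O_P(1)$ on the smaller disc. Vitali's theorem gives the convergence of values and derivatives at real points.

Since $\mathsf K(0)$ is a standard Cauchy matrix (Lemma A.2), the law of $S_\infty(0)$ given $\rho$ is the Poisson kernel. This completes the proof of Theorem 1.1. $\square$

### 6.3. Bounds for narrow resonances

We now prove Theorem 1.3.

*Upper bound.* A zero with $\gamma_j\le y$ contributes at least $1/y$ to (6.1) on $|x-x_j|\le\gamma_j$. Its contribution has integral $\pi$ on this interval. Hence
$$\nu_M([0,y])\le\mathbb E\big[\Theta'(0);\ \Theta'(0)\ge1/y\big].\tag{6.2}$$

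We have $\Theta'=2\operatorname{tr}\big((1+R_\infty^2)^{-1}\partial_zR_\infty\big)$. With $Q$ as in Lemma A.2, this gives at $z=0$
$$\Theta'\le2\,\big\|(R_\infty+i)^{-1}(\Im\mathsf R)^{1/2}(\mathsf K+i)\big\|^2\operatorname{tr}Q\le C\max_w\xi(\mathsf R_w)\,\operatorname{tr}Q .$$
For the last step we used $(\Im\mathsf R)^{1/2}(\mathsf K+i)=(R_\infty-\overline{\mathsf R})(\Im\mathsf R)^{-1/2}$.

The two factors on the right are independent. The first has all moments, by Lemma 3.1. The second satisfies $\mathbb P(\operatorname{tr}Q>t)\le Ct^{-1-M/2}$, by Lemma A.2. So (6.2) is at most $Cy^{M/2}$.

*Lower bound.* Let $\lambda_j$ be the smallest positive point of the process, and let $\mathsf K^{(j)}$ be (1.1) without its $j$-th term. Near $\lambda_j$, the equation $\det(R_\infty+i)=0$ reads
$$z-\lambda_j=g_j^t\,B(z)\,g_j,\qquad B=\big(\mathsf K^{(j)}+(\Re\mathsf R+i)(\Im\mathsf R)^{-1}\big)^{-1}.$$
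The function $B$ is holomorphic near $\lambda_j$ and independent of $g_j$. For some $c>0$, with positive probability, $\lambda_j\le1$ and $\|B\|\le1/c$ on $|z-\lambda_j|\le c$.

If moreover $y\le c$ and $0<|g_j|^2<cy$, Rouché's theorem gives a pole within distance $y$ of $\lambda_j$. This last condition has probability at least $c'y^{M/2}$. By stationarity, the lower bound follows. $\square$

## 7. Example: one lead

For $M=1$, the lead meets a vertex of degree 4, whose reflection coefficient is $-1/2$. The usual random matrix prescription takes $\rho=-1/2$. We check that the randomness of $\rho$ has an observable effect.

By Theorem 1.1 and Lemma A.2, the delay time $|L|^{-1}\partial_\sigma\arg S$ converges in law to
$$\frac{2}{\chi_3^2}\,P_\rho(\alpha),\qquad P_\rho(\alpha)=\frac{1-|\rho|^2}{|e^{i\alpha}-\rho|^2}.$$
Here $\chi_3^2$, $\rho$ and the uniform angle $\alpha$ are independent. The tail of this law is equivalent to $c\,\mathbb E[P_\rho(\alpha)^{3/2}]\,t^{-3/2}$, with $c$ an absolute constant.

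By the mean value property, $\mathbb E[P_\rho(\alpha)\mid\alpha]=P_{-1/2}(\alpha)$. But $\rho$ is not constant, because no constant solves the tree recursion. By Jensen's inequality, long delays are strictly more frequent than the usual prescription predicts, although the exponent is the same.

## 8. Open questions

- Does Theorem 1.1 hold for every sequence of cubic expanders of large girth, with rationally independent lengths bounded above and below?
- What is the limit when $M$ grows with $n$?
- For a given large graph with $g-1<M$, at which width does the exponent $M/2$ give way to the contribution of the shortest cycles?

## Appendix A. Cauchy matrices

Let $Z$ be a complex symmetric $N\times N$ matrix with $\Im Z>0$. The Cauchy law with parameter $Z$ has density
$$c_N\,(\det\Im Z)^{(N+1)/2}\,|\det(C-Z)|^{-(N+1)}$$
on real symmetric matrices $C$. The standard matrix $\mathcal C$ corresponds to $Z=i$. We use three classical facts.

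- These laws are equivariant under $C\mapsto-C^{-1}$ and under the real affine maps $C\mapsto WCW^t+X$ [Hu63, Br95].
- The Cayley transform of $\mathcal C$ is a COE matrix [Br95]. Thus $\mathcal C=\sum_j(N/\lambda_j^N)\,o_jo_j^t$, where $(o_j)$ is a Haar orthonormal basis independent of $(\lambda_j^N)$, and $(\lambda_j^N)$ converges to $(\lambda_j)$ [Me04].
- The number of COE eigenvalues in an arc containing $t$ of them on average has variance at most $C\log(2+t)$, uniformly in $N$ [NV21].

By symmetry and integration by parts, the last fact shows that $\sum_{|\lambda_j^N|>J}1/\lambda_j^N\to0$ in $L^2$ as $J\to\infty$, uniformly in $N$. In the same way, it shows that (1.1) converges and that $\mathsf K(iy)\to i$ as $y\to\infty$.

**Lemma A.1.** *Let $W=(W_1,W_2):\mathbb R^N\to\mathbb R^M\oplus\ell^2$, and let $X$ be self-adjoint. Assume that, along a sequence,*
$$W_1W_1^t\to Y,\qquad\|W_2\|\to0,\qquad\|W_2\|_{HS}\to1,\qquad\|X-X_0\oplus0\|\to0.$$
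*Put $\mathcal X=X+W\mathcal CW^t$. Then $[\mathcal X]$ converges in law to $X_0+Y^{1/2}\mathsf KY^{1/2}$. So do its value $\mathcal X_{11}$ and its derivative $\mathcal X_{12}\mathcal X_{21}$ at $z=0$.*

*Proof.–* Write $W\mathcal CW^t=\sum_jw_jw_j^t/\lambda_j^N$, with $w_j=\sqrt N\,Wo_j$. Given the eigenvalues, the part with $|\lambda_j^N|>J$ has mean $\big(\sum1/\lambda_j^N\big)WW^t$. By the formula for fourth moments of a Haar matrix, its variance in Hilbert–Schmidt norm is at most $C\|W\|_{HS}^4\sum(\lambda_j^N)^{-2}$. Both sums are over $|\lambda_j^N|>J$, so this part is uniformly small for large $J$.

For the finitely many other $j$, the vectors $\sqrt N\,W_1o_j$ converge in law to independent Gaussian vectors $Y^{1/2}g_j$. Moreover
$$N\langle W_2o_j,W_2o_l\rangle=\delta_{jl}\|W_2\|_{HS}^2+O_P\big(\|W_2\|\,\|W_2\|_{HS}\big)\to\delta_{jl}.$$
For exactly orthonormal second components, (5.2) shows that these terms give
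$$[\mathcal X](z)=X_0+\sum_{|\lambda_j|\le J}\frac{Y^{1/2}g_jg_j^tY^{1/2}}{\lambda_j-z}.$$
We conclude by letting $J\to\infty$. $\square$

The following delay time law is due to [BFB97]. We include a derivation in our normalization.

**Lemma A.2.** *The matrix $\mathsf K(0)$ is standard Cauchy. It is independent of*
$$Q=(1+\mathsf K(0)^2)^{-1/2}\,\partial_z\mathsf K(0)\,(1+\mathsf K(0)^2)^{-1/2},$$
*and each diagonal entry of $Q$ has the law of $1/\chi^2_{M+2}$.*

*Proof.–* Apply Lemma A.1 with $N=M+N'$, $X=0$ and $W=\mathrm{Id}_M\oplus N'^{-1/2}\mathrm{Id}_{N'}$. Put $T=(1+\mathcal C_{11}^2)^{-1/2}\mathcal C_{12}$. Then
$$\det(\mathcal C-i)=\det(\mathcal C_{11}-i)\,\det(\mathcal C_{22}-Z),\qquad \Im Z=1+T^tT.$$
Integrating over $\mathcal C_{22}$, we find that the density of $(\mathcal C_{11},T)$ is proportional to
$$\det(1+\mathcal C_{11}^2)^{-(M+1)/2}\,\det(1+TT^t)^{-(N'+2M+1)/2}.$$
The second factor is the density of $\mathcal W^{-1/2}$ times an independent standard Gaussian matrix, where $\mathcal W$ is a Wishart matrix with $2M+1$ degrees of freedom. So $Q$, which is the limit in law of $TT^t/N'$, has the law of $\mathcal W^{-1}$. The diagonal entries of $\mathcal W^{-1}$ have the law of $1/\chi^2_{M+2}$. $\square$
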